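\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\e{\epsilon}
\def\fa{{\mathfrak a}}
\def\cH{{\mathcal H}}
\def\cP{{\mathcal P}}
\def\cW{{\mathcal W}}
\def\cL{{\mathcal L}}
\def\bx{{\mathbf x}}
\def\sv{{\mathsf v}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator*{\res}{res}

\begin{document}
\title[Dissolving cusp forms branch by branch]{Dissolving cusp forms branch by branch, and termination of the Fermi conditions in genus one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
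Under perturbation a multiple embedded eigenvalue of a surface with cusps splits into branches, which may leave the critical line at different orders or not at all. The higher order Fermi's Golden Rules of Petridis--Risager describe their mean. We prove a rule for each branch, with any number of cusps, determine which cusp forms survive, and treat the eigenvalue $1/4$. For character perturbations in genus one we show that the dissolving conditions are met at a bounded order. Namely, for every Maa{\ss} cusp form $u$ with parameter $s_j=1/2+ir_j$, $r_j>0$, there are a cusp and an $n\le e^{C(1+r_j)}$ such that $L(u\otimes F^n,s)$ has no zero at $s_j$. Here $F$ is the antiderivative of the weight $2$ cusp form. Moreover, all these cusp forms dissolve in every direction that is not parallel to a period.
\end{abstract}
\maketitle

\section{Introduction}
A Maa{\ss} cusp form whose eigenvalue lies in the continuous spectrum is easily destroyed. Let $M$ be a surface of finite area with hyperbolic cusps $\fa=1,\dots,\mathfrak k$. Let $L(\e)$ be an analytic perturbation of its Laplacian, coming from a compactly supported change of metric or from a family of characters. Fix an eigenvalue $\lambda_j=s_j(1-s_j)$, where $s_j=1/2+ir_j$ and $r_j>0$, with eigenspace $V$ of dimension $m$. By the work of Phillips and Sarnak \cite{PS2}, $s_j$ splits into $m$ branches $s_{j,l}(\e)$, each of them a cuspidal eigenvalue or a resonance.

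Write $D_\fa(z,s,\e)=\sum_nD^{(n)}_\fa(z,s)\e^n/n!$ for the Eisenstein series of $L(\e)$. For one cusp Petridis and Risager \cite[Theorems 1.1 and 3.1]{PR} proved that, if $D^{(k)}$ is regular at $s_j$ for $k<n$, then
\begin{equation}\label{PRrule}
\frac{d^{2n}}{d\e^{2n}}\Big|_{\e=0}\sum_{l=1}^m\Re s_{j,l}(\e)=-\frac12\binom{2n}{n}\Big\lVert\res_{s=s_j}D^{(n)}(z,s)\Big\rVert^2 .
\end{equation}
Thus at least one branch dissolves exactly when some $D^{(n)}$ has a pole at $s_j$. This leaves two questions. The formula detects only the branches that leave first, so what happens to the others? And does a pole ever occur, and how many $D^{(n)}$ must be examined to find it? We answer the first question in general, and the second for character perturbations in genus one.

The case $n=1$ of (\ref{PRrule}) is the rule of \cite{PS1,PS2}. Other treatments, allowing multiplicities or several cusps, are in \cite{Pe1,Ba,LZ}. Higher order contact with the critical line was observed numerically by Avelin \cite{Av}; see also the survey \cite{PR2}. In an abstract setting Howland \cite{Ho} found the shape of the Puiseux series of the branches, and Cornean, Jensen and Nenciu \cite{CJN} studied the fourth order for a simple eigenvalue.

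On the arithmetic side, the first order condition is the non-vanishing of a Rankin--Selberg $L$-value. For Teichm\"uller deformations Luo \cite{Lu} verified it for a positive proportion of Hecke--Maa{\ss} forms. The higher conditions were related in \cite[\S4.3]{PR} to series $L(u\otimes F^n,s)$, whose non-vanishing at $s_j$ is a hypothesis there.

Let $n\ge1$, and let $p$ be a real polynomial of degree less than $2n$ with $p(0)=r_j$. We say that a branch has \emph{type} $\nu=(n,p)$, and \emph{order} $n$, if
\begin{equation}\label{type}
s_{j,l}(\e)=\tfrac12+ip(\e)+w_l\e^{2n}+o(\e^{2n}),\qquad \Re w_l<0 .
\end{equation}
A branch \emph{survives} if it is a cuspidal eigenvalue for all small $\e$. Limits of Eisenstein series are taken in $L^2$ on compact sets.

\begin{theorem}\label{branches}
Every branch survives or has a type. There is an orthogonal decomposition $V=V_\infty\oplus\bigoplus_\nu V_\nu$ with the following properties.
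\begin{enumerate}
\item $V_\infty$ is the limit as $\e\to0$ of the span of the surviving cusp forms, and $\dim V_\nu$ is the number of branches of type $\nu$.
\item The sum of the residues of $D_\fa(z,s,\e)$ at the branches of type $\nu=(n,p)$ is $\e^nb_{\nu,\fa}+O(\e^{n+1})$, with $b_{\nu,\fa}\in V_\nu$. There is a unique operator $W_\nu$ on $V_\nu$ such that, for $\Re w>0$,
\[
\lim_{\e\to0}\e^nD_\fa\big(z,\tfrac12+ip(\e)+w\e^{2n},\e\big)=(w-W_\nu)^{-1}b_{\nu,\fa}.
\]
These limits span $V_\nu$. They vanish if no branch has type $(n,p)$.
\item The coefficients $w_l$ of the branches of type $\nu$ are the eigenvalues of $W_\nu$, with multiplicity. If $v_l\in V_\nu$ is a unit eigenvector for $w_l$, then
\[
\Re w_l=-\frac12\sum_\fa|\langle b_{\nu,\fa},v_l\rangle|^2,\qquad
\sum_{l\text{ of type }\nu}\Re w_l=-\frac12\sum_\fa\norm{b_{\nu,\fa}}^2 .
\]
\end{enumerate}
\end{theorem}

The branches can be recovered from the polar parts of the $D_\fa^{(n)}$. Integrating over a small fixed circle about $s_j$, put
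\begin{equation}\label{moments}
\rho_{k,\fa}(\e)=\frac1{2\pi i}\oint(s-s_j)^kD_\fa(z,s,\e)\,ds=\sum_{n\ge0}\frac{\e^n}{n!}\res_{s=s_j}(s-s_j)^kD_\fa^{(n)}(z,s).
\end{equation}

\begin{corollary}\label{count}
For small $\e\ne0$ let $\mathcal R(\e)$ be the span of the $\rho_{k,\fa}(\e)$ with $0\le k<m$. Exactly $\dim\mathcal R(\e)$ branches dissolve. For these branches the numbers $s_{j,l}(\e)-s_j$ are the eigenvalues of the well-defined map $\rho_{k,\fa}\mapsto\rho_{k+1,\fa}$ of $\mathcal R(\e)$. The space $V_\infty$ is the orthogonal complement in $V$ of $\lim_{\e\to0}\mathcal R(\e)$.
\end{corollary}

\begin{remark}
The first sentence of Theorem \ref{branches} is Howland's dichotomy, which our argument reproves. Section \ref{sec3} also contains a version of (\ref{PRrule}) that is uniform in several parameters, and the corresponding results at $s_j=1/2$.
\end{remark}

Now let $M=\Gamma\backslash\mathbb H$, where $\Gamma$ is a cofinite Fuchsian group of genus one with cusps. Examples are $\Gamma_0(11)$ and the Fricke group of level $37$ studied in \cite[\S5]{PR}. Let $f$ span $S_2(\Gamma)$. A vector $\theta\in\R^2=\C$ gives the harmonic form
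\[
\omega_\theta=\theta_1\Re(f\,dz)+\theta_2\Im(f\,dz)
\]
and the characters $\exp(2\pi i\e\int_\gamma\omega_\theta)$. We call the line $\R\theta$ a \emph{direction}. Suppose that $f$ and $u\in V$ have the expansions $\sum a_ke(kz)$ and $\sum c_k\sqrt yK_{ir_j}(2\pi|k|y)e(kx)$ at $\fa$, where $e(x)=e^{2\pi ix}$. Following \cite{PR}, set
\[
L_\fa(u\otimes F^n,s)=\sum_{k\ge1}\Big(\sum_{k_1+\dots+k_n=k}\frac{a_{k_1}}{k_1}\cdots\frac{a_{k_n}}{k_n}\Big)\frac{c_{-k}}{k^{s-1/2}} .
\]
This series continues meromorphically to $\C$.

\begin{theorem}\label{genusone}
There is a constant $C=C(\Gamma)$ such that, with $N=e^{C(1+r_j)}$, the following hold for every embedded eigenvalue with $r_j>0$.
\begin{enumerate}
\item For every non-zero $u\in V$ there are a cusp $\fa$ and $1\le n\le N$ such that $L_\fa(u\otimes F^n,s)$ has no zero at $s_j$. If $m=1$, they can be chosen so that the value at $s_j$ is also finite.
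\item In all directions, with at most $N$ exceptions, all $m$ branches dissolve and the sum of their orders is at most $N$.
\item If a branch survives in the direction $\R\theta$, then $\R\theta$ contains a non-zero period of $f(z)\,dz$ of length at most $N$.
\end{enumerate}
\end{theorem}

\begin{remark}
In genus one, part (1) proves the non-vanishing assumed in the last theorem of \cite[\S4.3]{PR}. No arithmeticity or bound on multiplicities is needed. The exceptions in (3) do occur, see Example \ref{example}. We do not know whether survival along a line is always caused by a symmetry. Nor do we prove Theorem \ref{genusone} in higher genus, or claim that the size of $N$ is optimal.
\end{remark}

Sections \ref{sec2} and \ref{sec3} reduce the polar part of $D$ to a dissipative matrix, and apply Kato's reduction process \cite[II.2.3]{Ka} to it. The energy identity behind this is that of Lax--Phillips theory \cite{LP,PS2}. The rank arguments are the Kalman and Hautus criteria of control theory. In Section \ref{sec4} we use non-unitary characters, in the spirit of Thomas's complex quasi-momenta \cite{Th}. This lets us move $\lambda_j$ to $0$, where eigenfunctions are harmonic and explicit.

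\section{Background and preliminaries}\label{sec2}
We allow $M$ to have cone points, and $\e$ to consist of several real parameters. We assume the following. The $L(\e)$ are self-adjoint second order differential operators on $L^2(M)$, with $L(0)=\Delta$. They equal $\Delta$ outside a fixed compact set. The forms $\mathcal E_\e$ of $-L(\e)$ are analytic in $\e$ as bounded forms on $H^1(M)$.

Metric perturbations take this form after conjugation by the square root of the ratio of the area elements. This multiplies $D$ by a factor $1+O(|\e|)$ independent of $s$, and affects none of our statements. For characters see Section \ref{sec4}. We regard $D=(D_\fa)$ and $\rho_k=(\rho_{k,\fa})$ as rows.

Fix a height $y_0>1$ above the support of the perturbation. Let $\Lambda$ remove the zero Fourier coefficient on $y>y_0$ in each cusp. Put $\cH=\Lambda L^2(M)$ and $\cH^1=\Lambda H^1(M)$, where Dirichlet integrals are taken over $M$ cut along $y=y_0$. Let $\cH^{-1}$ be the antidual of $\cH^1$. The inclusion $\cH^1\subset\cH$ is compact \cite{LP,CdV}.

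Let $\beta:\cH^1\to\C^{\mathfrak k}$ be $y_0^{-1/2}$ times the vector of zero coefficients at $y_0$, taken from below. With $\zeta=s-1/2$ define
\[
A(\e)=\mathcal E_\e-\tfrac14-\tfrac12\beta^*\beta,\qquad P(\zeta,\e)=A(\e)+\zeta\beta^*\beta+\zeta^2 .
\]
These are Fredholm operators $\cH^1\to\cH^{-1}$ of index zero. The form $A$ defines a self-adjoint operator on $\cH$ with discrete spectrum.

Suppose that $(L(\e)+s(1-s))u=0$, and that $u$ has polynomial growth and vector of zero coefficients $y^{1/2}v(\log(y/y_0))$. Green's formula gives $P\Lambda u=\beta^*(v'(0)+\zeta v(0))$. In particular
\begin{equation}\label{Dformula}
\Lambda D(s,\e)=2\zeta y_0^{\zeta}P(\zeta,\e)^{-1}\beta^* .
\end{equation}
Likewise the eigenvectors of $A$ killed by $\beta$ are exactly the cusp forms, since for them $v(0)=v'(0)=0$. An eigenspace of cusp forms therefore splits off from $P$ as a direct summand, on which $P=\zeta^2+r^2$.

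The characteristic values of $P$ near $ir_j\neq0$ are the numbers $s_{j,l}(\e)-1/2$, with multiplicity. Indeed, if $Pu=0$, the imaginary part of $\langle Pu,u\rangle$ gives $|\beta u|^2+2\Re\zeta\norm u^2=0$. So there are none with $\Re\zeta>0$, and those with $\Re\zeta=0$ come from cusp forms. If $\Phi$ is the scattering matrix, applying $\beta$ to (\ref{Dformula}) gives
\[
\det(-y_0^{-2\zeta}\Phi)=\det(I-2\zeta\beta P(\zeta)^{-1}\beta^*)=\det\big(P(\zeta)^{-1}P(-\zeta)\big).
\]
Algebraic multiplicities are additive under products \cite{GS}. Hence for $\Re\zeta<0$ the multiplicity is the order of the pole of $\det\Phi$. Near $s=1/2$ we also count singular points as characteristic values of $P$.

\begin{lemma}\label{riesz}
Let $r_j\ge0$, and let $m'$ be the algebraic multiplicity of $ir_j$ for $P(\cdot,0)$. There are $\Psi:\C^{m'}\to\cH^1$, $\Xi:\cH^{-1}\to\C^{m'}$ and a matrix $T$, all analytic in $\e$, such that $P^{-1}-\Psi(\zeta-T)^{-1}\Xi$ is holomorphic in a fixed disc about $ir_j$, and
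\begin{equation}\label{left}
\Xi A+T\Xi\beta^*\beta+T^2\Xi=0 .
\end{equation}
The eigenvalues of $T$ are the characteristic values in the disc. The map $(\Psi,\Psi T)$ is injective and $(T\Xi,\Xi)$ is surjective.
\end{lemma}

\begin{proof}
Define $J_0,J_1:\cH^1\times\cH\to\cH\times\cH^{-1}$ by $J_0(u,v)=(v,-Au)$ and $J_1(u,v)=(u,\beta^*\beta u+v)$. Eliminating $v$ shows that $\zeta J_1-J_0$ is equivalent to $P\oplus I$, and that the upper right entry of its inverse is $P^{-1}$.

Put $Q=\frac1{2\pi i}\oint(\zeta J_1-J_0)^{-1}d\zeta$. By the Riesz decomposition of a linear pencil \cite[Theorem IV.1.1]{GGK}, $QJ_1$ and $J_1Q$ are projections that reduce the pencil. Between their ranges $J_1$ has inverse $Q$. Between their kernels the pencil is invertible throughout the disc.

Choose an analytic frame $X$ of the range of $QJ_1$, write $Q=XY$, and set $T=YJ_0X$. The polar part of the inverse pencil is $X(\zeta-T)^{-1}Y$. Moreover $J_0X=J_1XT$ and $YJ_0=TYJ_1$. In components these identities give $X=(\Psi,\Psi T)$, $Y=(T\Xi,\Xi)$, and (\ref{left}).
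\end{proof}

\section{Dissolving conditions for every branch}\label{sec3}
\subsection{Main statements}
Besides Theorem \ref{branches} we prove two results in which $\e$ may have several components. The moments are then defined by the integral in (\ref{moments}).

\begin{theorem}\label{uniform}
If $r_j>0$, then for all small $\e$
\[
\sum_{l=1}^m\big(\tfrac12-\Re s_{j,l}(\e)\big)=\frac{1+O(|\e|)}2\sum_\fa\norm{\Lambda\rho_{0,\fa}(\e)}^2 .
\]
\end{theorem}

The error is relative, so the formula remains informative near the zeros of $\rho_0$. For one parameter and one cusp its leading Taylor coefficient is (\ref{PRrule}). At the bottom of the continuous spectrum the constant changes. For other aspects of this point see \cite{PS2,Pe2}.

\begin{theorem}\label{threshold}
Let $s_j=1/2$. Let $m(\e)$ be the number of independent cusp forms of $L(\e)$ with eigenvalue near $1/4$, and $m=m(0)$. Let $h$ be the dimension of the span of the $D_\fa(z,1/2,0)$.
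\begin{enumerate}
\item The pairs $(\rho_{k,\fa},\rho_{k+1,\fa})$, $k\ge-1$, span a space of dimension $h+2(m-m(\e))$.
\item If $h=0$, the $2m$ singular points near $1/2$ satisfy
\[
\sum_{l=1}^{2m}\big(\tfrac12-\Re s_{j,l}(\e)\big)=\frac{1+O(|\e|)}4\sum_\fa\norm{\Lambda\rho_{0,\fa}(\e)}^2 .
\]
\end{enumerate}
\end{theorem}

\subsection{Polar structure of $D(z,s,\e)$}
\begin{proposition}\label{model}
Let $r_j>0$. The maps in Lemma \ref{riesz} can be chosen so that $B=2T\Xi\beta^*$ satisfies
\begin{equation}\label{energy}
T+T^*=-BB^*,\qquad T(0)=ir_j,\qquad B(0)=0 .
\end{equation}
There is an analytic row $\widehat\Psi(\e)$ of $m$ functions of polynomial growth, with $\widehat\Psi(0)$ an orthonormal basis of $V$, such that
\begin{equation}\label{polar}
D(s,\e)=\widehat\Psi(\e)(\zeta-T(\e))^{-1}B(\e)+H(\zeta,\e).
\end{equation}
Here $H$ is analytic in $(\zeta,\e)$ near $(ir_j,0)$.
\end{proposition}

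\begin{proof}
At $\e=0$ the pencil is $\zeta^2+r_j^2$ on $V$, and is invertible at $ir_j$ on the complement. So $m'=m$ and $T(0)=ir_j$. We may take $\Psi(0)$ to be an isometry onto $V$, and then $\Xi(0)=\Psi(0)^*/(2ir_j)$.

The Hermitian matrix $G=\Xi A\Xi^*+T\Xi\Xi^*T^*$ has $G(0)=I/2$. Multiply (\ref{left}) on the right by $\Xi^*T^*$ and add the adjoint. This gives
\[
TG+GT^*=-2T\Xi\beta^*\beta\Xi^*T^*=-\tfrac12BB^* .
\]
With $S=(2G)^{1/2}$, replace $(\Psi,T,\Xi)$ by $(\Psi S,S^{-1}TS,S^{-1}\Xi)$. Now $G=I/2$, which proves (\ref{energy}).

For a holomorphic scalar function $g$, the matrix $(g(\zeta)-g(T))(\zeta-T)^{-1}$ is holomorphic. The zero coefficient of $D$ on $y>y_0$ is $y^sI+y^{1/2}(y/y_0)^{-\zeta}(\beta\Lambda D-y_0^\zeta I)$. Hence (\ref{Dformula}) gives (\ref{polar}) with
\[
\widehat\Psi=\big(\Psi+1_{y>y_0}\,y^{1/2}\beta\Psi\,(y/y_0)^{-T}\big)y_0^{T},
\]
where the row $\fa$ of $\beta\Psi$ is used in the cusp $\fa$.
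\end{proof}

It follows that $\rho_k=\widehat\Psi(T-ir_j)^kB$. Thus
\begin{equation}\label{kalman}
(\rho_0,\dots,\rho_{m-1})=\widehat\Psi K,\qquad K=\big(B,(T-ir_j)B,\dots,(T-ir_j)^{m-1}B\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{uniform}]
By the trace of (\ref{energy}), the left side is $\frac12\operatorname{tr}BB^*$. Also $\Lambda\rho_0=\Lambda\widehat\Psi B$, and $\Lambda\widehat\Psi$ is an isometry up to $O(|\e|)$.
\end{proof}

\begin{lemma}\label{control}
If $T+T^*=-BB^*$, the columns of the matrices $T^kB$, $k\geq0$, span the spectral subspace of $T$ for the open left half-plane.
\end{lemma}

\begin{proof}
The orthogonal complement $U$ of the span is the largest $T^*$-invariant subspace of $\ker B^*$. On $U$ we have $T=-T^*$. So $U$ reduces $T$ and carries only imaginary spectrum. Conversely, if $Tv=\zeta v$, then $2\Re\zeta\,|v|^2=-|B^*v|^2$. If $\Re\zeta\ge0$, this forces $B^*v=0$ and $T^*v=-\zeta v$, so $v\in U$.
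\end{proof}

\subsection{Separating the branches}
In this subsection $\e$ is one real parameter. The point is that Kato's reduction can be arranged to preserve (\ref{energy}) exactly.

\begin{lemma}\label{blocks}
There is an analytic matrix $Y(\e)$, with $Y(0)$ unitary, such that $YTY^{-1}=\bigoplus T_\nu$ and $YB=(B_\nu)$, where $T_\nu+T_\nu^*=-B_\nu B_\nu^*$. Each block is of one of two kinds:
\begin{enumerate}
\item[(i)] $T_\nu(\e)$ is an imaginary scalar and $B_\nu=0$;
\item[(ii)] $T_\nu=ip(\e)+\e^{2n}W_\nu(\e)$ and $B_\nu=\e^nb_\nu(\e)$. Here $(n,p)$ is as in (\ref{type}), $W_\nu$ and $b_\nu$ are analytic, and the spectrum of $W_\nu(0)$ lies in the open left half-plane.
\end{enumerate}
Different blocks of kind (ii) have different pairs $(n,p)$.
\end{lemma}

\begin{proof}
Say that a block is at stage $k$ if it is written as $T=ip(\e)+\e^kW(\e)$, with $p$ real of degree less than $k$. We start with the whole matrix at stage $1$.

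We have $\e^k(W+W^*)=-BB^*$ for both signs of $\e$. Hence $W(0)+W(0)^*\le0$, with equality if $k$ is odd. As in Lemma \ref{control}, the eigenspace of each imaginary eigenvalue reduces $W(0)$. Divide the spectrum of $W(0)$ into groups: each imaginary eigenvalue separately, and all the remaining eigenvalues together. The corresponding Riesz projections of $W(\e)$ are analytic, and are orthogonal at $\e=0$.

By Gram--Schmidt choose analytic matrices $Y_\nu$ whose rows are orthonormal bases of the row spaces of these projections. Then $Y_\nu T=T_\nu Y_\nu$, where $T_\nu=Y_\nu TY_\nu^*$, and
\[
T_\nu+T_\nu^*=-(Y_\nu B)(Y_\nu B)^* .
\]
Stacking the $Y_\nu$ gives a matrix that is unitary at $\e=0$ and makes $T$ block diagonal.

The non-imaginary group occurs only for $k=2n$. It gives a block of kind (ii), since taking traces shows $Y_\nu B=O(\e^n)$. An imaginary eigenvalue $ic$ gives a block at stage $k+1$, with polynomial $p+c\e^k$. We repeat the process on that block, making no change of basis when there is only one group. Different blocks at the same stage have different polynomials.

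There are at most $m-1$ proper splittings. After the last one, a block for which the process never stops has only imaginary scalars as Taylor coefficients. It is therefore of kind (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{branches}]
Write $\widehat\Psi Y^{-1}=(\widehat\Psi_\nu)$. At $\e=0$ this is again an orthonormal basis of $V$. Let $V_\infty$ be spanned by its blocks of kind (i), and let $V_\nu$ be spanned by the block of kind (ii) with pair $\nu$.

The eigenvalues of a block of kind (ii) have the form (\ref{type}), with $w_l$ running over the eigenvalues of $W_\nu(0)$. For a block of kind (i), the identity $J_0X=J_1XT$ puts the corresponding columns of $\Psi Y^{-1}$ in the kernel of $P$ at an imaginary point. They are cusp forms, and by counting multiplicities they span all the surviving ones. This proves the dichotomy and (1).

Use $\widehat\Psi_\nu(0)$ to regard $W_\nu=W_\nu(0)$ as an operator on $V_\nu$, and the columns $b_{\nu,\fa}$ of $b_\nu(0)$ as elements of $V_\nu$. Then
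\begin{equation}\label{limitenergy}
W_\nu+W_\nu^*=-\sum_\fa\langle\,\cdot\,,b_{\nu,\fa}\rangle b_{\nu,\fa}.
\end{equation}
Pairing with $v_l$, and taking the trace, gives (3).

Branches of different types are distinct for small $\e\ne0$. By (\ref{polar}) the sum of residues in (2) is therefore $\e^n\widehat\Psi_\nu(\e)b_\nu(\e)$.

Now let $\zeta=ip(\e)+w\e^{2n}$ with $\Re w>0$. A block $\nu'=(n',p')$ contributes to $\e^nD$ the term
\[
\e^{n+n'}\widehat\Psi_{\nu'}\big(\kappa-\e^{2n'}W_{\nu'}(\e)\big)^{-1}b_{\nu'}(\e),\qquad \kappa=i(p-p')+w\e^{2n}.
\]
Since $\Re\kappa>0$ and the spectrum of $W_{\nu'}(0)$ is in the open left half-plane, this is $O\big(|\e|^{n+n'}/(|\kappa|+\e^{2n'})\big)$. If $n'\ne n$, it tends to zero because $|\kappa|\gg\e^{2n}$. If $n'=n$ and $p'\ne p$, it tends to zero because $|\kappa|\gg|\e|^{2n-1}$. If $\nu'=\nu$, it tends to the stated limit. Also $\e^nH\to0$.

By (\ref{limitenergy}) and Lemma \ref{control} the vectors $W_\nu^kb_{\nu,\fa}$ span $V_\nu$. These are the coefficients of the limit at $w=\infty$. So the limits span $V_\nu$ and determine $W_\nu$.
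\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
By (\ref{kalman}) and Lemma \ref{control}, $\widehat\Psi$ maps the spectral subspace of $T$ for the open left half-plane isomorphically onto $\mathcal R(\e)$. It carries $T-ir_j$ to the shift. In particular $\mathcal R(\e)$ is spanned by the blocks $\widehat\Psi_\nu(\e)$ of kind (ii), and tends to $\bigoplus V_\nu$.
\end{proof}

\begin{remark}\label{minor}
Suppose that an $m\times m$ minor of $K(\e)$ vanishes to finite order $N$. Then all branches dissolve. The sum of their orders is at most $N$, because the rows of $YK$ in the block $(n,p)$ are divisible by $\e^n$.
\end{remark}

\subsection{The eigenvalue $1/4$}
\begin{proof}[Proof of Theorem \ref{threshold}]
Write $\ker A(0)=V\oplus V'$ orthogonally, with $V$ the cusp forms. On $V$ we have $P(\zeta,0)=\zeta^2$. On $V'$ the form $\partial_\zeta P(0,0)=\beta^*\beta$ is positive definite. So on $V^\perp$ the inverse of $P(\zeta,0)$ has at most a simple pole, whose residue is the inverse of this form on $V'$. By (\ref{Dformula}) the $\Lambda D_\fa(z,1/2,0)$ span $V'$. Thus $m'=2m+h$, in agreement with \cite{PS2}.

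Fix a small $\e$ and split off the $m(\e)$ cusp forms. The remaining pencil has $2m+h-2m(\e)$ characteristic values in the disc. Apply the construction of Lemma \ref{riesz} to it. Then
\[
(\Lambda\rho_k,\Lambda\rho_{k+1})=2(\Psi,\Psi T)\,y_0^T\,T^{k+1}\Xi\beta^*,\qquad k\ge-1 .
\]
Truncation is injective on the span of the moments, as their zero coefficients are analytic in $y$. So (1) follows if the columns of the $T^k\Xi\beta^*$, $k\geq0$, span the whole space.

If they do not, there is a row $\sv\ne0$ with $\sv T=\zeta\sv$ and $\sv\Xi\beta^*=0$. The function $u=(\sv\Xi)^*$ is non-zero, because $(T\Xi,\Xi)$ is surjective. It satisfies $\beta u=0$ and, by (\ref{left}), $Au=-\bar\zeta^2u$. It is thus a cusp form with eigenvalue near $1/4$ that is orthogonal to all such forms, a contradiction.

Now let $h=0$. Let $\Theta(\e)$ be an analytic isometry of $\C^m$ onto the spectral subspace of $A(\e)$ near $0$. Put $\mathsf a=\Theta^*A\Theta$ and $\mathsf c=\beta\Theta$; both are $O(|\e|)$. Write
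\[
(A+\zeta^2)^{-1}=\Theta(\mathsf a+\zeta^2)^{-1}\Theta^*+R_1(\zeta),\qquad Z=I+\zeta\beta R_1\beta^* .
\]
If the disc is small, $R_1$ and $Z^{-1}$ are holomorphic in it. We have
\[
P^{-1}\beta^*=(A+\zeta^2)^{-1}\beta^*\big(Z+\zeta\mathsf c(\mathsf a+\zeta^2)^{-1}\mathsf c^*\big)^{-1}.
\]
On the boundary circle this is $(\zeta^{-2}\Theta\mathsf c^*+R_1\beta^*)Z^{-1}+O(|\e|\norm{\mathsf c})$. Hence $\Lambda\rho_0=2\Theta\mathsf c^*+O(|\e|\norm{\mathsf c})$.

The characteristic values are the zeros of $\det(\mathsf a+\zeta^2)\,g(\zeta)$, where
\[
g=\det\big(I+\zeta Z^{-1}\mathsf c(\mathsf a+\zeta^2)^{-1}\mathsf c^*\big).
\]
The zeros of the first factor add up to $0$. On the circle $\log g=\zeta^{-1}\operatorname{tr}(Z^{-1}\mathsf c\mathsf c^*)+O(|\e|\norm{\mathsf c}^2)$. By the argument principle the sum of the characteristic values is
\[
-\frac1{2\pi i}\oint\log g\,d\zeta=-(1+O(|\e|))\operatorname{tr}\mathsf c\mathsf c^* .
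\]
Comparison with the formula for $\Lambda\rho_0$ proves (2).
\end{proof}

\section{Character varieties in genus one}\label{sec4}
\subsection{Complex characters}
Scale $f$ so that its period lattice $\cL$ has covolume one. The dual lattice is then $\cL^*=i\cL$. The antiderivative $F=x_1+ix_2$ identifies the compactification of $M$ with $\T=\C/\cL$. We put the first cusp at $0$, and write $\bx=(x_1,x_2)$ and $e_\xi=e(\xi\cdot\bx)$ for $\xi\in\cL^*$. The hyperbolic measure is $\mu$.

For $\theta\in\C^2$ choose a smooth function $\psi_\theta$ on $\T$, linear in $\theta$, such that $\alpha_\theta=\omega_\theta+d\psi_\theta$ vanishes near the cusps. As in \cite[\S4]{PR}, put $L(\theta)=e(-\int\alpha_\theta)\,\Delta\,e(\int\alpha_\theta)$. For real $\theta$ this is a family as in Section \ref{sec2}. The objects $P,T,\Xi,B,\widehat\Psi,K$ extend holomorphically to small complex $\theta$.

Put $R=e^{C_0(1+r_j)}$, where $C_0$ is large in terms of $\Gamma$. Until further notice, $C$ and all implied constants depend only on $\Gamma$. We study lines $\theta=t\theta_0$, $t\in\C$, of two kinds.
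\begin{itemize}
\item[I.] $\theta_0=(1,i)$, so that $\omega_\theta=tf(z)\,dz$.
\item[II.] $\theta_0$ is a real unit vector that is not parallel to any non-zero period of length at most $2R^3$. After rotating $f$ we may take $\theta_0=(1,0)$.
\end{itemize}

\begin{proposition}\label{lower}
In both cases there are an integer $\iota$ and $c>0$ such that
\[
|\sv K(t\theta_0)|\ge c\,|t|^{m\iota}|\sv|
\]
for all rows $\sv\in\C^m$ and all small complex $t$. In case I we have $m,\iota\le R^C$.
\end{proposition}

\subsection{An estimate for large characters}
Assume $|\Im\theta|\le2R$ and $|\Re\theta|\le2R^2$. The positive flat Laplacian, conjugated by $e(\theta\cdot\bx)$, has the symbol $\sigma_\theta(\xi)=4\pi^2(\xi+\theta)\cdot(\xi+\theta)$. Regarding the real vectors $\Re\theta$ and $\Im\theta$ as complex numbers, we have
\[
|\sigma_\theta(\xi)|=4\pi^2|\xi-\xi^+|\,|\xi-\xi^-|,\qquad \xi^\pm=-\Re\theta\pm i\Im\theta .
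\]
Put $\norm u_\theta^2=\sum_\xi|\sigma_\theta(\xi)||\hat u(\xi)|^2$. Norms of this kind were used by Haberman and Tataru \cite{HT}. Note that $\norm u_\theta=\norm u_{\bar\theta}$.

Fix $\delta>0$ such that $10\delta$ is smaller than $1$ and than every non-zero $|\xi|$. Call $\xi$ \emph{far} if $|\xi+\Re\theta|\ge4R$. Call it \emph{good} if it is far, or if $|\Im\theta|\ge R$ and both $|\xi-\xi^\pm|\ge\delta$.

At each cusp $q=e(z)$ is a holomorphic coordinate on $\T$, and $d\mu$ is $|q|^{-2}\log^{-2}|q|$ times Lebesgue measure. Let $\Lambda_R$ subtract the means over the circles $|q|=\mathrm{const}$ in each cusp disc $|q|<1/R$. We take $C_0$ so large that these discs lie in $y>y_0$. Put
\[
\Lambda_\theta u=e(-\theta\cdot\bx)\Lambda_R\big(e(\theta\cdot\bx)u\big),\qquad \cW_\theta(u,v)=\int\Lambda_\theta u\,\overline{\Lambda_{\bar\theta}v}\,d\mu .
\]
Let $G_\theta u$ be the mean of $e(\theta\cdot\bx)u$ over $|q|=1/R$ at the first cusp. Both $\cW_\theta$ and $G_\theta$ are holomorphic in $\theta$.

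On each disc $|e(\theta\cdot\bx)|$ varies by a bounded factor, and the discs have $\mu$-measure $O(1/\log R)$. Therefore, for all $\xi$,
\begin{equation}\label{waves}
\sup|\Lambda_\theta e_\xi|+|G_\theta e_\xi|\ll1,\qquad \cW_\theta(e_\xi,1)=\int e_\xi\,d\mu+O(1/\log R).
\end{equation}

\begin{lemma}\label{thomas}
If $u\in H^1(\T)$ has only good frequencies, then
\[
\norm{\Lambda_\theta u}_{L^2(\mu)}\ll\frac{\norm u_\theta}{\log R},\qquad |G_\theta u|\ll\norm u_\theta .
\]
\end{lemma}

\begin{proof}
For far $\xi$ we have $|\sigma_\theta(\xi)|\asymp|\xi+\Re\theta|^2$. For the other good $\xi$, both distances $|\xi-\xi^\pm|$ lie in $[\delta,6R]$ and one of them is at least $R$. Counting lattice points gives
\[
\sum_{\text{good}}|\sigma_\theta|^{-3/2}\ll R^{-1},\qquad \sum_{\text{good, not far}}|\sigma_\theta|^{-1}\ll1 .
\]
By the first bound and the Hausdorff--Young and H\"older inequalities, $\norm u_{L^6(\T)}\ll R^{-1/3}\norm u_\theta$.

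Let $\mathcal B$ be a cusp disc, or a disc of radius $1/R$ about an elliptic point. Put $u^\flat=e(\Re\theta\cdot\bx)u$. The far part of $\nabla u^\flat$ has $L^2$-norm $O(\norm u_\theta)$. By the second bound the rest is $O(R\norm u_\theta)$ pointwise. Together with the $L^6$ estimate this gives, for Lebesgue measure,
\begin{equation}\label{local}
\norm{\nabla u^\flat}_{L^2(\mathcal B)}+R\norm{u^\flat}_{L^2(\mathcal B)}\ll\norm u_\theta .
\end{equation}
The same bound holds for $U=e(\theta\cdot(\bx-\bx_0))u$, where $\bx_0$ is the centre of $\mathcal B$. The trace inequality, scaled to $\mathcal B$, now bounds $G_\theta u$.

On a cusp disc, Wirtinger's inequality on each circle gives
\[
\int_{\mathcal B}|\Lambda_RU|^2d\mu\le(\log R)^{-2}\norm{\nabla U}^2_{L^2(\mathcal B)} .
\]
Near an elliptic point of order $k$ the density of $\mu$ is $\asymp|\bx-\bx_0|^{2/k-2}$, which lies in some $L^p$ with $p>1$. So the scaled Sobolev inequality and (\ref{local}) give $\int_{\mathcal B}|u|^2d\mu\ll R^{-2/k}\norm u_\theta^2$.

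Outside all the discs the density has $L^{3/2}$-norm $O(R^{2/3}/\log^2R)$. The main contribution comes from $\int_{1/R}^{1/2}r^{-2}|\log r|^{-3}dr\ll R/\log^3R$ at the cusps. H\"older's inequality and the $L^6$ estimate complete the proof.
\end{proof}

\subsection{Moving the eigenvalue to zero}
\begin{proof}[Proof of Proposition \ref{lower}]
\emph{Step 1: a finite-dimensional problem.} In case I put
\[
\Omega_0=\{|t|<R\},\qquad \Sigma=\tfrac12\overline{\cL^*},\qquad\lambda=\tau .
\]
In case II put
\[
\Omega_0=\{|\Re t|<R^2,\ |\Im t|<R\},\qquad \Sigma=\cL^*\cup\overline{\cL^*},\qquad\lambda=\tau e^{-t^2/R^2}.
\]
Here $\overline{\cL^*}$ is the complex conjugate lattice, and $|\tau|\le2\lambda_j$. Each component of the open $\delta$-neighbourhood of $\Sigma$ consists of at most two discs. Let $\Omega$ be the union of $\Omega_0$ and the components that meet its closure. Then $\partial\Omega$ lies outside $\Omega_0$, at distance at least $\delta$ from $\Sigma$. On the closure of $\Omega$ the assumptions on $\theta$ hold, and $|\lambda|\le2e^4\lambda_j$. So $|\lambda|/\log^2R$ is as small as we wish if $C_0$ is large.

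On $H^1(\T)$ consider the form
\[
\cP(u,v)=\sum_\xi\sigma_\theta(\xi)\hat u(\xi)\overline{\hat v(\xi)}-\lambda\cW_\theta(u,v).
\]
In case I we have $\sigma_\theta(\xi)=4\pi^2\xi(\bar\xi+2t)$, so $\cP(u,1)=-\lambda\cW_\theta(u,1)$. In this case we divide that row by $-\lambda$. That is, we redefine $\cP(u,1)=\cW_\theta(u,1)$, and keep $\cP(u,v)$ when $\hat v(0)=0$.

Call $\xi$ \emph{low} if $|\xi|\le R^3$, and \emph{high} otherwise. There are $d\asymp R^6$ low frequencies. High frequencies are far, so Lemma \ref{thomas} and a Neumann series show that the high--high block of $\cP$ is invertible. For low $\xi$ there is thus a unique $\mathsf Ee_\xi$ such that $\mathsf Ee_\xi-e_\xi$ is high and $\cP(\mathsf Ee_\xi,v)=0$ for all high $v$. By (\ref{waves}), $\norm{\mathsf Ee_\xi-e_\xi}_\theta\ll|\lambda|$.

Define a $d\times d$ matrix $\mathsf S$, a row $\mathsf g$, and two determinants by
\[
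\mathsf S_{\eta\xi}=\cP(\mathsf Ee_\xi,e_\eta),\quad \mathsf g_\xi=G_\theta\mathsf Ee_\xi,\quad g_1=\det\mathsf S,\quad g_2=\det(\mathsf S+\mathbf 1\mathsf g),
\]
where $\mathbf 1$ is the column of ones. These are holomorphic in $(t,\tau)$. The entries are at most $R^C$, so $|g_1|,|g_2|\le\exp(R^C)$. The map $\mathsf E$ identifies $\ker\mathsf S$ with $\ker\cP$. At $(0,\lambda_j)$ the latter contains $V$, whence $m\le d$.

\emph{Step 2: $g_1\ne0$ for $t\in\partial\Omega$.} In case I we have $\{\xi^+,\xi^-\}=\{0,-2\bar t\}$ and $|\Im\theta|=|t|\geq R$, so all $\xi\ne0$ are good. Let $u=c+u'$ lie in $\ker\cP$, where $c=\hat u(0)$. The row $\cW_\theta(u,1)=0$ and (\ref{waves}) give $|c|\ll\norm{\Lambda_\theta u'}_{L^2(\mu)}$. The other rows and Lemma \ref{thomas} give
\[
\norm{u'}_\theta\ll\frac{|\lambda|}{\log R}\norm{\Lambda_\theta u}_{L^2(\mu)}\ll\frac{|\lambda|}{\log^2R}\norm{u'}_\theta .
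\]
Hence $u=0$.

In case II we have $\{\xi^+,\xi^-\}=\{-t,-\bar t\}$. If $|\Im t|\ge R$, all frequencies are good, and the same estimate applies to $u$ itself. Otherwise $|\Re t|\ge R^2$, so $|\lambda|\le2\lambda_je^{4-R^2}$. Then $\mathsf S=\operatorname{diag}(\sigma_\theta)+O(|\lambda|R^C)$ is invertible, since $|\sigma_\theta|\ge\delta^2$.

\emph{Step 3: the fibre $\tau=0$.} Here $\mathsf Ee_\xi=e_\xi$. If $\sigma_\theta(\xi)=0$, then $e(\theta\cdot\bx)e_\xi$ is harmonic, so $\mathsf g_\xi=1$ by the mean value property. If the row $\xi$ of $\mathsf S$ vanishes, then $g_2$ is the determinant of $\mathsf S$ with that row replaced by $\mathsf g$.

In case I the matrix $\mathsf S$ is diagonal except for the row $0$, and $g_1=\cW_\theta(1,1)\prod_{\eta\ne0}\sigma_\theta(\eta)$. By (\ref{waves}) its zeros have the form $t=-\bar\xi/2$ with $\xi\ne0$. At such a point $\mathsf g_0=\mathsf g_\xi=1$, and
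\begin{equation}\label{key}
g_2=\big(\cW_\theta(1,1)-\cW_\theta(e_\xi,1)\big)\prod_{\eta\ne0,\xi}4\pi^2\eta(\bar\eta-\bar\xi).
\end{equation}
The real part of the first factor is
\[
\int(1-\cos2\pi\xi\cdot\bx)\,d\mu+O(1/\log R).
\]
The integral is positive for each $\xi\ne0$. It tends to $\mu(M)$ as $\xi\to\infty$, by the Riemann--Lebesgue lemma. It is therefore bounded below in terms of $\Gamma$. So $|g_2|\ge\exp(-R^C)$ at every zero of $g_1(\cdot,0)$.

In case II the matrix $\mathsf S$ is diagonal, and $\sigma_\theta(\xi)=0$ forces $\xi_1=-\Re t$. Two distinct low frequencies with the same first coordinate would differ by $i$ times a real period of length at most $2R^3$. This is excluded. So at a zero of $g_1$ exactly one $\sigma_\theta(\xi)$ vanishes, and $g_2=\prod_{\eta\ne\xi}\sigma_\theta(\eta)\ne0$.

\emph{Step 4: the resultant.} By Step 2 the number of zeros $t_k(\tau)$ of $g_1(\cdot,\tau)$ in $\Omega$, with multiplicity, is independent of $\tau$. By Step 3 it is at most $2d$. The symmetric function
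\[
\mathsf R(\tau)=\prod_kg_2(t_k(\tau),\tau)
\]
is holomorphic on $|\tau|\le2\lambda_j$, is bounded by $\exp(R^C)$, and has $\mathsf R(0)\ne0$. Let $\iota$ be its order of vanishing at $\lambda_j$. In case I we have $|\mathsf R(0)|\ge\exp(-R^C)$, and Jensen's formula gives $\iota\le R^C$.

Let $\mathcal O$ be the ring of holomorphic germs at $(0,\lambda_j)$. By Weierstrass division, $\mathcal O/(g_1)$ is free of finite rank over $\C\{\tau-\lambda_j\}$. The determinant of multiplication by $g_2$ on it is the factor of $\mathsf R$ coming from the zeros $t_k$ near $0$. The order of this determinant is the length of the cokernel, so $\dim_\C\mathcal O/(g_1,g_2)\le\iota$. Hence $t^\iota\in(g_1,g_2)$, and
\begin{equation}\label{loj}
|t|^\iota\ll|g_1|+|g_2|\qquad\text{near }(0,\lambda_j).
\end{equation}
Here and below the implied constants may depend on $r_j$ and $\theta_0$.

\emph{Step 5: back to the matrix $K$.} Let $v\in H^1(\T)$ have low part $v_1$. Then $\norm{v-\mathsf Ev_1}_{H^1}\ll\norm{\cP v}_{H^{-1}}$. Cramer's rule for $\mathsf S$ and for $\mathsf S+\mathbf 1\mathsf g$, together with (\ref{loj}), gives
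\begin{equation}\label{apriori}
|t|^\iota\norm v_{H^1}\ll\norm{\cP v}_{H^{-1}}+|G_\theta v| .
\end{equation}
Since $\lambda$ is near $\lambda_j\ne0$, this also holds for the original form $\cP$, without the division of a row.

Let $\lambda=1/4-\zeta^2$, and let $u\in\cH^1$ satisfy $\beta u=0$. The Dirichlet integral is conformally invariant, and points are removable for $H^1$. So $v=e(\psi_\theta)u$ lies in $H^1(\T)$. In each cusp $e(\theta\cdot\bx)v$ is a constant multiple of $u$. Therefore $G_\theta v=0$, and
\[
\cP(v,v')=\big\langle P(\zeta,\theta)u,\ \Lambda(e(-\psi_{\bar\theta})v')\big\rangle,\qquad v'\in H^1(\T).
\]
By Wirtinger's inequality $\Lambda:H^1(\T)\to\cH^1$ is bounded. Thus (\ref{apriori}) gives
\begin{equation}\label{observe}
|t|^\iota\norm u_{\cH^1}\ll\norm{P(\zeta,t\theta_0)u}_{\cH^{-1}}+|\beta u|
\end{equation}
for $\zeta$ near $ir_j$, when $\beta u=0$. Using a bounded right inverse of $\beta$, we obtain it for all $u\in\cH^1$.

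For the bilinear pairing $\int uv\,d\mu$, the transpose of $P(\zeta,\theta)$ is $P(\zeta,-\theta)$. Apply (\ref{observe}) at $-t$ to the transpose of $\sv\Xi(t\theta_0)$, whose norm is $\asymp|\sv|$. By (\ref{left}),
\[
\Xi P=(\zeta-T)\big(\Xi\beta^*\beta+(\zeta+T)\Xi\big),\qquad 2\zeta\Xi\beta^*=B+2(\zeta-T)\Xi\beta^* .
\]
It follows that $|t|^\iota|\sv|\ll|\sv(\zeta-T)|+|\sv B|$ for every row $\sv$.

Let $\zeta_1,\dots,\zeta_m$ be the eigenvalues of $T$, and put $\sv_k=\sv\prod_{l\le k}(\zeta_l-T)$. The last inequality gives $|t|^\iota|\sv_{k-1}|\ll|\sv_k|+|\sv K|$ for $1\le k\le m$. Since $\sv_m=0$, we conclude that $|t|^{m\iota}|\sv|\ll|\sv K|$.
\end{proof}

\subsection{Special values and dissolving}
\begin{proof}[Proof of Theorem \ref{genusone}]
Take $N=R^C$ with $C$ large. For (3), a direction that contains no non-zero period of length at most $N$ falls under case II. By Proposition \ref{lower}, $K$ has rank $m$ along it for small $t\ne0$. So all branches dissolve, by Corollary \ref{count}.

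For (2), case I and the Cauchy--Binet formula show that some $m\times m$ minor of $K(t(1,i))$ vanishes to order at most $m^2\iota\le N$. As a function of $\theta\in\C^2$, this minor therefore has a lowest homogeneous term of degree $N_1\le N$. That term vanishes on at most $N_1$ real lines. On every other real line the minor has order $N_1$, and Remark \ref{minor} applies.

For (1), let $y_\fa$ be the height function at $\fa$. For real $\theta$ and $\Re s>1$,
\[
e\big(\psi_\theta(z)-\psi_\theta(\fa)\big)D_\fa(z,s,\theta)=\sum_{\gamma\in\Gamma_\fa\backslash\Gamma}e\Big(-\int_\fa^{\gamma z}\omega_\theta\Big)y_\fa(\gamma z)^s .
\]
Since $y|f|$ is bounded, the integrals grow at most logarithmically in $1/y_\fa(\gamma z)$. So we may differentiate term by term. Each homogeneous Taylor term gives a polynomial identity in $\theta$, into which we may substitute $\theta=t(1,i)$.

Multiply by $u$, integrate over $M$, and unfold. For large $\Re s$ the coefficient of $t^n$, $n\ge1$, is $(-1)^n/n!$ times
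\begin{equation}\label{unfold}
I_{n,\fa}(s)=\sqrt\pi\,(4\pi)^{1/2-s}\,\frac{\Gamma(s+s_j-1)\Gamma(s-s_j)}{\Gamma(s)}\,L_\fa(u\otimes F^n,s).
\end{equation}
This is the computation of \cite[\S4.3]{PR}. It uses
\[
\int_0^\infty e^{-x}K_\nu(x)x^{z-1}dx=\sqrt\pi\,2^{-z}\,\frac{\Gamma(z+\nu)\Gamma(z-\nu)}{\Gamma(z+1/2)} .
\]
By (\ref{Dformula}) the identity continues meromorphically in $s$.

Now take $\sv(t)=\int_Mu\,e(\psi_\theta)\widehat\Psi(\theta)\,d\mu$, with $\theta=t(1,i)$. As $\bar u\in V$, we have $\sv(0)\ne0$. By (\ref{kalman}) the entries of $\sv(t)K(\theta)$ are
\[
e(\psi_\theta(\fa))\sum_{n\ge1}\frac{(-t)^n}{n!}\res_{s=s_j}(s-s_j)^kI_{n,\fa}(s),\qquad 0\le k<m .
\]
By Proposition \ref{lower} one of them vanishes to order at most $m\iota\le N$. So some $I_{n,\fa}$ with $n\le N$ has a pole at $s_j$. The Gamma factor in (\ref{unfold}) has exactly a simple pole there. Hence $L_\fa(u\otimes F^n,s)$ has no zero at $s_j$.

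If $m=1$, then $T$ is a scalar. By (\ref{polar}), the first $I_{n,\fa}$ that has a pole has a simple one, and the $L$-value is finite.
\end{proof}

\begin{example}\label{example}
Let $\Gamma$ be the commutator subgroup of $\mathrm{PSL}_2(\Z)$, which has genus one and one cusp. The orientation-reversing elements of $\mathrm{PGL}_2(\Z)$ induce six reflections of $\T$ that fix the cusp. Each reflection fixes a line of harmonic forms, and is a symmetry of the twisted problems along that line. Functions that are odd under it have no zero Fourier coefficient, so the Laplacian has discrete spectrum on them.

An odd Maa{\ss} form for $\mathrm{PSL}_2(\Z)$ is odd under all six reflections. It therefore survives in six directions, so the exceptions in Theorem \ref{genusone} cannot be removed. If its eigenvalue is simple for $\Gamma$, then $B(\theta)$ vanishes on six lines, and hence to order at least six at $0$. The rules (\ref{PRrule}) with $n\le5$ then detect nothing in any direction. By Theorem \ref{genusone} the form nevertheless dissolves in all but finitely many directions.
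\end{example}

\end{document}
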